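# Densest packings of nearly spherical ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Congruent ellipsoids can pack three-dimensional space more densely than balls. For ellipsoids close to a ball, the best known arrangement is the laminated crystal of Donev, Stillinger, Chaikin and Torquato (2004), in which two orientations alternate between square layers. We prove that this crystal is a densest packing whenever the ratio $\alpha$ of the longest to the shortest axis is sufficiently close to one. The result covers prolate, oblate and triaxial ellipsoids, and competing packings may have arbitrary positions and orientations. It gives an exact formula for the packing density, which depends only on $\alpha$ and equals $(\pi/\sqrt{18})\bigl(1+\frac1{16}\log^2\alpha+O(\log^4\alpha)\bigr)$. The crystal is the only periodic packing with this density. The proof derives a cost for defects from the local inequality of Hales and Ferguson. It then solves the second-order problem on every stacking of triangular layers by explicit inequalities on tetrahedra and bipyramids. A symmetry argument removes the higher-order error.

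**Keywords:** ellipsoid packing; packing density; Kepler conjecture; Barlow packings; second-order perturbation

**MSC classification:** 52C17; 52C25; 52A40

## 1 Introduction

The packing density $\delta(K)$ of a convex body $K\subset\mathbb R^3$ is the largest proportion of space that nonoverlapping congruent copies of $K$ can fill. It is known for few bodies that do not tile. For the ball it is $\pi/\sqrt{18}$, by the theorem of Hales (2005). A linear map turns an optimal ball packing into a packing of parallel ellipsoids with the same density. Ellipsoids may also rotate, however, and this freedom produces denser packings.

This paper determines $\delta(K)$ for all ellipsoids sufficiently close to a ball. Let $K$ have semi-axes $r_1\ge r_2\ge r_3$ and aspect ratio $\alpha=r_1/r_3$. Theorem 3.1 shows that there is an $\alpha_0>1$ such that, whenever $\alpha<\alpha_0$, the density $\delta(K)$ equals
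$$
\delta^*(\alpha)=\frac{\pi(1+\alpha^2)}{6\alpha\,h(\alpha)},\qquad 
h(\alpha)=\min_{t\ge0}\Bigl(\sqrt{1+\alpha^2t^2}+\sqrt{1+t^2}-\frac{2\alpha t}{\sqrt{1+\alpha^2}}\Bigr). \tag{1.1}
$$
This is the density of the packing found by Donev et al. (2004), which we call the *laminate*. Our contribution is the matching upper bound, together with uniqueness among periodic packings.

To describe the argument, scale $K$ so that $r_1^2+r_2^2+r_3^2=3$. A copy of $K$ centered at the origin then has support function $\sqrt{|u|^2+2\,u\cdot Qu}$, where $Q$ is symmetric and traceless with eigenvalues $\lambda_i=(r_i^2-1)/2$. Let $\mathcal O$ be the set of these matrices, and put $\varepsilon=\lambda_1-\lambda_3$. A packing assigns a matrix $Q_x\in\mathcal O$ to each center $x$.

Near an optimal ball packing, the first-order change in volume is a minimax value. The outer infimum is over orientations. The inner supremum is over equilibrium stresses, which are the systems of contact forces that no displacement of the centers can relax. The uniform stress shows that this value is zero. It is attained whenever the displacements $d_x$ of the centers satisfy
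$$
u\cdot(d_y-d_x)=u\cdot(Q_x+Q_y)u \tag{1.2}
$$
at every contact, where $u$ is the unit vector from $x$ to $y$. We call such data *compatible*. The optimal packing is therefore selected at second order, among all compatible data on all stackings of triangular layers.

Three obstacles arise. The second-order problem is nonconvex and has infinitely many variables. We solve it by adding terms that cancel between neighboring cells, after which the sharp bound holds separately on clusters of four or five ellipsoids. Next, a dense packing may contain defects, and even a proportion of order $\varepsilon$ could affect the answer. We show that every defect has a cost independent of $\varepsilon$. Last, a Taylor expansion leaves an error of order $\varepsilon^3$. We use the symmetry of the laminate to bound the change in this error by a small multiple of the second-order deficit.

**Related literature.** The closest work concerns constructions of ellipsoid packings. In the plane, ellipses pack no better than discs (Fejes Tóth, 1950). Bezdek and Kuperberg (1991) showed that very elongated ellipsoids pack better than balls, and Wills (1991) improved their construction. Donev et al. (2004) discovered the laminate, which exceeds $\pi/\sqrt{18}$ arbitrarily close to the ball and reaches $0.7707$ at $\alpha=\sqrt3$. They raised the problem of identifying the best packing of slightly aspherical ellipsoids, and asked whether some crystal gives a sharp increase in density at $\alpha=1$, as random packings do. Theorem 3.1 solves this problem, and Corollary 3.1 answers the question negatively. Jin et al. (2017) found numerically that other crystals are denser for some triaxial ellipsoids with $1.365<\alpha<1.5625$, so a restriction on $\alpha$ is to be expected. To our knowledge, $\delta(K)$ was not previously known for any ellipsoid other than the ball. Bezdek and Kuperberg (2010) survey the bodies whose density is known.

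A second line of work studies perturbations of the ball. Kallus (2014, 2015) uses first-order expansions of lattice and double-lattice packings to obtain lower bounds related to Ulam's conjecture. The first-order gain in these expansions vanishes in the ellipsoidal directions. Donev et al. (2007) develop a first-order theory for ellipsoids near disordered jammed ball packings. An upper bound on $\delta(K)$ requires control of all packings, including nonperiodic and defective ones.

Our proof also draws on the theory of crystallization. Its one deep input is the computer-assisted local inequality of Hales (2005), with its equality case, in the formulation of Ferguson and Hales (2006). Separating defects from regions made of nearly regular tetrahedra and octahedra is a feature of the work of Flatley and Theil (2015). Rearranging an energy so that it can be minimized cluster by cluster is the idea behind the $m$-potentials of Holsztyński and Sławny (1978). The rearrangement needed here is explicit and requires no computer.

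**Outline.** Section 2 gives four examples. Section 3 states the main theorem and reduces it to packings with nearly regular cells. Section 4 solves the second-order problem, and Section 5 treats the remainder. Section 6 concludes, and Appendix A contains the proofs.

### 1.1 Notation

#### 1.1.1 General notation

For a symmetric matrix $Q$, write $Q(u,v)=u\cdot Qv$ and $Q(u)=Q(u,u)$. Let $A:B=\operatorname{tr}(A^\top B)$ and $|A|^2=A:A$. The triple $(i,j,k)$ always denotes a cyclic permutation of $(1,2,3)$. Positive constants $c$ and $C$ may change between lines. They, and the constants in $O(\cdot)$, depend on neither the ellipsoid nor the packing.

Repeating the part of a packing inside a large cube shows that $\delta(K)$ is the supremum of the densities of periodic packings. We therefore work with periodic packings, and enlarge the period so that the neighborhoods we consider do not wrap around. Sums and cardinalities refer to one fundamental domain, whose volume is $\mathcal V$.

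#### 1.1.2 Barlow packings

A *Barlow packing* is a close-packed stack of triangular layers of unit balls. Its centers are called *sites*, and touching pairs are *edges*. The edges define a tiling by regular tetrahedra and octahedra, called *cells*, of volumes $\frac16\cdot4\sqrt2$ and $\frac23\cdot4\sqrt2$. Each site lies in eight tetrahedra and six octahedra, and each edge lies in two cells of each kind. The twelve edge directions at any site satisfy
$$
\sum uu^\top=4I. \tag{1.3}
$$

A layer is a *twin layer* if its two neighboring layers are mirror images. Half of its triangles, written $\triangle$, separate two tetrahedra, which together form a *bipyramid*. The other half, written $\triangledown$, separate two octahedra. Each edge of the layer lies in one triangle of each kind. Every face outside the twin layers separates a tetrahedron from an octahedron.

A site $x$ of a unit-ball packing $V$ is *$\eta$-regular* if there is a Barlow packing such that, within distance $100$ of $x$, each site of either packing is within $\eta$ of a site of the other. For small $\eta$, joining sites at distance less than $2.51$ defines edges and cells near $x$. We then set
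$$
Y(x)=\sum_{\Omega\ni x}\frac{\operatorname{vol}\Omega}{|\Omega|},
$$
where $|\Omega|\in\{4,6\}$ is the number of vertices of the cell $\Omega$.

## 2 Examples

The following arrangements show different features of the second-order problem. We return to them in Section 4.1.

**Example 1** (Parallel ellipsoids). Let $Q_x$ be constant, and apply the corresponding linear map to any Barlow packing. The density is $\pi/\sqrt{18}$.

**Example 2** (The laminate). Let $\ell=2r_1r_3/\sqrt{r_1^2+r_3^2}$, and place centers at
$$
\bigl(m_1\ell,\ m_2\ell,\ m_3r_2h(\alpha)\bigr),\qquad m\in\mathbb Z^3,\quad m_1+m_2+m_3\text{ even}.
$$
Use the matrix $\Lambda=\operatorname{diag}(\lambda_1,\lambda_3,\lambda_2)$ when $m_3$ is even, and $\Lambda'=\operatorname{diag}(\lambda_3,\lambda_1,\lambda_2)$ when $m_3$ is odd.

Each ellipsoid touches four others in its layer, because $(\ell/2)^2(r_1^{-2}+r_3^{-2})=1$. The Minkowski sum of two differently oriented ellipsoids has support function $\sqrt{r_1^2t^2+r_2^2}+\sqrt{r_3^2t^2+r_2^2}$ at both $(t,0,1)$ and $(0,t,1)$. By the definition of $h$, each ellipsoid therefore also touches four others in each adjacent layer. For small $\varepsilon$, all remaining pairs are far apart. The volume per ellipsoid is $v^*=2\ell^2r_2h(\alpha)$, and the density is $\delta^*(\alpha)$.

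The symmetry group of the laminate is transitive on sites. It has two orbits of edges, those within layers and those between layers. It contains the three coordinate reflections through each site.

**Example 3** (Tilted layers). Suppose that $\lambda_2=0$. On the square layers of the face-centered cubic packing, let $Q_x$ alternate between $\pm\frac\varepsilon2(e_1e_3^\top+e_3e_1^\top)$. These data are compatible with zero displacement, so first-order analysis does not distinguish them from the laminate.

**Example 4** (A propeller). Again let $\lambda_2=0$. Take a triangle $\triangle$ with unit normal $n$, and let $\chi_j$ be the counterclockwise unit tangent to its circumcircle at vertex $j$. Assign the matrix $\frac\varepsilon2(\chi_jn^\top+n\chi_j^\top)$ to that vertex. This is the critical configuration on twin layers.

## 3 Model and optimal density

**Theorem 3.1.** *There is an $\alpha_0>1$ such that every ellipsoid $K\subset\mathbb R^3$ with aspect ratio $1<\alpha<\alpha_0$ satisfies $\delta(K)=\delta^*(\alpha)$. Every periodic packing of congruent copies of $K$ with this density is congruent to the laminate.*

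**Corollary 3.1.** *As $\alpha\to1$, uniformly in the middle semi-axis,*
$$
\delta(K)=\frac{\pi}{\sqrt{18}}\Bigl(1+\frac{\log^2\alpha}{16}+O(\log^4\alpha)\Bigr).
$$

**Remark 3.1** (The threshold). The proof gives no numerical value for $\alpha_0$, because the cost of a defect is obtained by compactness from the equality case of Hales's theorem.

### 3.1 Reduction to nearly regular cells

The first step concerns balls alone. A packing is *saturated* if no ball can be added to it.

**Proposition 3.1** (Cost of defects). *For every sufficiently small $\eta>0$ there is a $c_\eta>0$ with the following property. Every periodic saturated packing $V$ of unit balls has a set $V_0$ of $\eta$-regular sites such that*
$$
\mathcal V\ge\sum_{x\in V_0}Y(x)+(4\sqrt2+c_\eta)\,|V\setminus V_0|.
$$

This bound retains the exact volume of the regular region, with no loss at its boundary. We fix one such $\eta$.

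Now take a periodic packing of copies of $K$. Its centers form a packing of balls of radius $r_3$, which we extend to a periodic saturated packing $V$. Apply Proposition 3.1 at this scale. For a large constant $M$, let
$$
U=\{x\in V_0:\ x\text{ is the center of an ellipsoid and }Y(x)\le4\sqrt2\,r_3^3+M\varepsilon\}.
$$
Let $N=|V\setminus U|$ count the defects, and let $U^\circ$ consist of the sites at distance at least $50$ from $V\setminus U$.

The volume of a nearly regular cell has positive derivative in each edge length. Hence the cells at a site of $U$ have edge lengths $2+O(\varepsilon)$. Tetrahedra and octahedra are infinitesimally rigid, and so are clusters of them joined along faces. The sites near any $x\in U^\circ$ are therefore within $O(\varepsilon)$ of a Barlow packing.

For an edge $e=xy$, let $\hat u_e$ be its direction and put $S=Q_x+Q_y$ and $D=Q_x-Q_y$. Its *strain* is $\tau_e=(|y-x|^2-4)/8$. Let $\bar\tau_e\in[\lambda_3,\lambda_1]$ be the strain at which the two ellipsoids would touch if their orientations and $\hat u_e$ were held fixed. The *gap* $\gamma_e=\tau_e-\bar\tau_e$ is nonnegative. Let $\Gamma$ be the sum of the gaps over edges meeting $U^\circ$.

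Define the nonlinear part $q$ of the volume of a tetrahedron $T$ or an octahedron $O$ by
$$
\frac{\operatorname{vol}T}{4\sqrt2}=\frac16+\frac1{12}\sum_{e\subset T}\tau_e+q(T),\qquad 
\frac{\operatorname{vol}O}{4\sqrt2}=\frac23+\frac16\sum_{e\subset O}\tau_e+q(O). \tag{3.1}
$$
By symmetry and scaling, $q$ has no constant or linear term.

**Definition 3.1.** A *local function* $H(x)$ is a smooth function of the positions and traceless matrices in a cluster of radius at most $10$ around $x$. It is defined near the *base point*, where the cluster is Barlow and the matrices vanish. It may depend on the stacking near $x$, but not on $K$, and it is invariant under isometries and under relabeling of the cluster. It has *order $k$* if its Taylor series at the base point has no terms of degree less than $k$. We write $H^*$ for its value on the laminate.

The linear part of $\bar\tau_e$ is $S(\hat u_e)/2$, as shown in (A.4) below. Together with (1.3), this implies that
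$$
\Phi(x)=\sum_{\Omega\ni x}\frac{q(\Omega)}{|\Omega|}+\frac14\sum_{e\ni x}\Bigl(\bar\tau_e-\frac12S(\hat u_e)+Q_x(\hat u_e)\Bigr)
$$
is a local function of order two.

**Proposition 3.2.** *The laminate satisfies $v^*=4\sqrt2\,(1+\Phi^*)$. If $M$ is a sufficiently large constant and $\varepsilon$ is sufficiently small, then every periodic packing satisfies*
$$
\frac{\mathcal V-|V|v^*}{4\sqrt2}\ge\frac\Gamma2+\varepsilon N+\sum_{x\in U^\circ}\bigl(\Phi(x)-\Phi^*\bigr).
$$

We fix such an $M$ from now on.

## 4 Second-order results

We express matrices in coordinates fitted to the packing. The *frame* of a cluster is the orthogonal part of the isometry that best fits its Barlow model to it, in the least-squares sense. The frame of a site is that of the cluster formed by the site and its twelve neighbors. In the laminate, the frames of all sites and tetrahedra agree with the coordinate axes.

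The model tetrahedron has vertices $s/\sqrt2$, where $s\in\{\pm1\}^3$ and $s_1s_2s_3=1$. Write its four matrices as
$$
Q_s=\bar Q+\frac12\sum_{k}s_kP_k .
$$
The traceless matrices $P_k$ have fifteen independent entries. We collect them in vectors $a,b,g,\sigma,d\in\mathbb R^3$, defined by
$$
a_k=(P_k)_{ij},\quad b_k=(P_k)_{kk},\quad g_k=\tfrac12\bigl((P_k)_{ii}-(P_k)_{jj}\bigr),\quad 
\sigma_k+d_k=(P_i)_{ik},\quad \sigma_k-d_k=(P_j)_{jk}.
$$
With $a_0=a_1+a_2+a_3$, set
$$
f_T=-\frac{|g|^2}{16}+\frac{7|b|^2}{64}+\frac{7|\sigma|^2}{24}+\frac{5|d|^2}{24}+\frac{|a|^2+5a_0^2}{48}. \tag{4.1}
$$
This form is invariant under the symmetries of the tetrahedron.

Twin layers contribute one more term. Choose a positively oriented orthonormal basis $(u,t,n)$ with $n$ normal to a triangle $\triangle$, and put
$$
z=Q(n),\qquad p=p_1+\mathrm ip_2=\tfrac12\bigl(Q(u)-Q(t)\bigr)+\mathrm iQ(u,t),\qquad v=v_1+\mathrm iv_2=Q(u,n)+\mathrm iQ(t,n). \tag{4.2}
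$$
Number the vertices of $\triangle$ counterclockwise. Let $\omega=e^{2\pi\mathrm i/3}$ and $p^\pm=\frac13\sum_jp(Q_j)\omega^{\mp j}$, and define $v^\pm$ in the same way. Set
$$
J_\triangle=\frac13\bigl(|p^+|^2-|p^-|^2\bigr)-\frac{11}{48}\bigl(|v^+|^2-|v^-|^2\bigr). \tag{4.3}
$$

If a tetrahedron $T$ belongs to no bipyramid, let
$$
F_T=f_T,\qquad \kappa_T=\varepsilon-\max_k|g_k|\ge0,
$$
computed in the frame of $T$. If $T$ and $T'$ form a bipyramid with common face $\triangle$, let
$$
F_T=F_{T'}=\tfrac12(f_T+f_{T'})+J_\triangle,\qquad \kappa_T=\kappa_{T'}=\varepsilon,
$$
computed in the frame of the bipyramid.

**Proposition 4.1** (Expansion). *There is a local function $\mathcal R$ of order three such that*
$$
\sum_{x\in U^\circ}\Phi(x)=\sum_{x\in U^\circ}\Bigl(-|Q_x|^2+\frac18\sum_{T\ni x}F_T+\mathcal R(x)\Bigr)+O(\varepsilon\Gamma+\varepsilon^2N).
$$
*The identity also holds for the laminate, with all sites included and no error term.*

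The displacements have disappeared from the quadratic terms. Moreover, $|Q_x|^2$ is the same for all ellipsoids. It remains to minimize $F_T$.

**Proposition 4.2** (Cluster inequality). *There is a $c>0$ such that, whenever all the matrices lie in $\mathcal O$,*
$$
F_T\ge-\frac{\varepsilon^2}{16}+c\,\varepsilon\kappa_T .
$$

### 4.1 Examples revisited

*Example 1 (continued).* All $P_k$ vanish, so $F_T=0$ on every stacking.

*Example 2 (continued).* Here $P_1=P_2=0$ and $P_3=\pm\varepsilon\operatorname{diag}(1,-1,0)$. Thus $\kappa_T=0$ and $F_T=-\varepsilon^2/16$, so the laminate attains equality in Proposition 4.2. Proposition 4.1 gives
$$
\Phi^*=-|\Lambda|^2-\frac{\varepsilon^2}{16}+\mathcal R^*. \tag{4.4}
$$

*Example 3 (continued).* The only nonzero coordinates are $\sigma_1=-d_1=\pm\varepsilon/2$, and $F_T=\varepsilon^2/8$. Tilted layers are worse than parallel ellipsoids.

*Example 4 (continued).* If both apexes of the bipyramid carried the zero matrix, then $F_T$ would equal $-\varepsilon^2/16$. The propeller loses to the laminate only because its apexes must also be copies of $K$.

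## 5 Exact optimality

The preceding results identify the density up to $O(\varepsilon^3)$. To remove this error, we measure the departure of a packing from the laminate by
$$
\mathcal E=\Gamma+\sum_T\kappa_T+\varepsilon N,
$$
where the sum is over tetrahedra meeting $U^\circ$.

**Proposition 5.1** (Remainder). *For sufficiently small $\varepsilon$, every local function $\mathcal R$ of order three satisfies*
$$
\Bigl|\sum_{x\in U^\circ}\bigl(\mathcal R(x)-\mathcal R^*\bigr)\Bigr|\le C\varepsilon^2\mathcal E,
$$
*where $C$ depends only on $\mathcal R$. If $\mathcal E=0$, then the packing is congruent to the laminate.*

Such a bound need not hold site by site. A small rotation of one ellipsoid can change $\mathcal R$ to first order while changing $\kappa_T$ only to second order. The reflections of the laminate make these first-order changes cancel in the sum. Since the terms of Sections 3 and 4 contribute at least $c\varepsilon\mathcal E$, the remainder is absorbed.

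## 6 Conclusion

For ellipsoids of small aspect ratio, the packing density is given by (1.1). Of the infinitely many optimal stackings of balls, only the face-centered cubic one survives the perturbation, and the ellipsoids take two orientations.

Two questions remain. One is to obtain an explicit value of $\alpha_0$, for which this proof would need a quantitative form of Hales's equality case. The other is to find the true range in which the laminate is optimal. The computations of Jin et al. (2017) suggest that this range depends on the middle semi-axis, although (1.1) does not.

## A Proofs

### A.1 Proofs of Theorem 3.1 and Corollary 3.1

Example 2 shows that $\delta(K)\ge\delta^*(\alpha)$. For any periodic packing, Propositions 3.2 and 4.1 and equation (4.4) give
$$
\frac{\mathcal V-|V|v^*}{4\sqrt2}\ge\frac\Gamma2+\varepsilon N+\frac18\sum_{x\in U^\circ}\sum_{T\ni x}\Bigl(F_T+\frac{\varepsilon^2}{16}\Bigr)+\sum_{x\in U^\circ}\bigl(\mathcal R(x)-\mathcal R^*\bigr)-C(\varepsilon\Gamma+\varepsilon^2N).
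$$
By Propositions 4.2 and 5.1, the right side is at least $c\varepsilon\mathcal E$ for small $\varepsilon$. There are at most $|V|$ ellipsoids, so the volume per ellipsoid is at least $v^*$. Equality forces $\mathcal E=0$, and the packing is then the laminate. Since $\varepsilon=\log\alpha+O(\log^2\alpha)$, this proves the theorem.

For the corollary, (4.4) gives $v^*=4\sqrt2\,(1-|\Lambda|^2-\varepsilon^2/16+O(\varepsilon^3))$, while
$$
\operatorname{vol}K=\tfrac{4\pi}3\det(I+2\Lambda)^{1/2}=\tfrac{4\pi}3\bigl(1-|\Lambda|^2+O(\varepsilon^3)\bigr).
$$
Their ratio has the stated quadratic term. The function $\delta^*$ is smooth near $1$ and satisfies $\delta^*(1/\alpha)=\delta^*(\alpha)$, so its expansion in $\log\alpha$ has no cubic term. ∎

### A.2 Proof of Proposition 3.1

We use the following results. Ferguson and Hales (2006; Sections 1–3 of the arXiv version) decompose space into certain simplices with vertices in $V$, called the Q-system, and modified Voronoi cells covering the rest. Each such simplex $\Sigma$ has a score $\operatorname{sc}(\Sigma,x)$ at each vertex $x$. Its *share* at $x$ is
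$$
\bigl(\operatorname{sol}(\Sigma,x)/3-\operatorname{sc}(\Sigma,x)/4\bigr)/\delta_{\rm oct},
$$
where $\operatorname{sol}$ is the solid angle and $\delta_{\rm oct}$ is the ball density in a regular octahedral cell. The four shares sum to $\operatorname{vol}\Sigma$. Let $Z(x)$ be the volume of the modified Voronoi cell at $x$ plus all the shares at $x$. Making the choices in the construction periodically gives $\sum_xZ(x)=\mathcal V$.

The number $Z(x)$ is a decreasing affine function of the score of the decomposition star at $x$. This star records the nearby sites, and its score is a continuous function on a compact space. The main theorems of Hales (2005, Section 1) state, in this notation, that
$$
Z(x)\ge4\sqrt2. \tag{A.1}
$$
They also state that, for any star attaining equality, the sites within distance $2.51$ of the center form the face-centered cubic or hexagonal close-packed kissing arrangement. A packing with one of these arrangements at every site is Barlow (Hales, 2012, Section 1.3).

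**The cost of an irregular site.** Let $\mathcal B$ be the set of sites that are not $\eta$-regular. We claim that there are $L_0,c_0>0$ such that
$$
\sum_{|y-x|\le L_0}\bigl(Z(y)-4\sqrt2\bigr)\ge c_0\qquad\text{for all }x\in\mathcal B. \tag{A.2}
$$
Otherwise there are saturated packings, irregular at the origin, for which the sum over $|y|\le k$ is less than $1/k$. Pass to a subsequence along which the sites and their stars converge locally. Every limiting star attains equality in (A.1), so the limiting packing is Barlow. This contradicts irregularity at the origin.

**Interpolation between $Z$ and $Y$.** For a cell $\Omega$, let $X(\Omega)$ be the sum of $|y-y'|-2$ over its edges $yy'$. For regular $x$, let $X(x)=\sum_{\Omega\ni x}X(\Omega)$. By (3.1), $Y(x)-4\sqrt2\ge cX(x)$.

For small $\beta>0$ and large $L$, define weights by $\theta(x)=0$ on $\mathcal B$ and
$$
\theta(x)=\min\bigl\{1,e^{\beta(\operatorname{dist}(x,\mathcal B)-L)}\bigr\}
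$$
elsewhere. Let $V_0=\{x:\operatorname{dist}(x,\mathcal B)\ge L\}$. Then
$$
\mathcal V-4\sqrt2\,|V|=\sum(1-\theta)(Z-4\sqrt2)+\sum\theta\,(Y-4\sqrt2)+\sum\theta\,(Z-Y). \tag{A.3}
$$

By Lemma A.1 below, a cell contributes to the last sum at most $CX(\Omega)$ times the oscillation of $\theta$ on its vertices, in absolute value. Cells with all vertices in $V_0$ contribute nothing. Cells meeting $\mathcal B$ contribute at most $Ce^{-\beta L}|\mathcal B|$ in total. On any other cell, the oscillation is at most $C\beta\theta(x)$, where $x$ is a vertex outside $V_0$. For small $\beta$, these last contributions are absorbed by the terms of the middle sum with $x\notin V_0$.

Fix such a $\beta$. For large $L$ we have $\theta\le1/2$ within distance $L_0$ of $\mathcal B$. By (A.1) and (A.2), the first sum in (A.3) is then at least $c_1|\mathcal B|$, with $c_1>0$ independent of $L$. Increasing $L$ gives
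$$
\mathcal V-4\sqrt2\,|V|\ge\sum_{x\in V_0}\bigl(Y(x)-4\sqrt2\bigr)+\tfrac12c_1|\mathcal B|.
$$
Since $|V\setminus V_0|\le CL^3|\mathcal B|$, the proposition follows. ∎

**Lemma A.1.** *For small $\eta$, each cell $\Omega$ with an $\eta$-regular vertex has shares $Z(\Omega,x)$ at its vertices that sum to $\operatorname{vol}\Omega$ and satisfy*
$$
\bigl|Z(\Omega,x)-\operatorname{vol}\Omega/|\Omega|\bigr|\le CX(\Omega).
$$
*At every regular site, $Z(x)=\sum_{\Omega\ni x}Z(\Omega,x)$.*

*Proof.* Near a regular site, the Q-system consists of the tetrahedral cells and of four quarters of each octahedral cell that has a diagonal of length at most $\sqrt8$. Each remaining octahedron is divided among its own vertices by the Voronoi rule. This defines the shares and gives both summation properties.

By the scoring rules of Ferguson and Hales, the score of each of these simplices is one of finitely many convex combinations of the functions
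$$
\operatorname{vor}(\Sigma,y)=4\bigl(\operatorname{sol}(\Sigma,y)/3-\delta_{\rm oct}\operatorname{vol}\Sigma_y\bigr).
$$
Here $y$ is a vertex, and $\operatorname{vol}\Sigma_y$ is the analytically continued volume of its Voronoi part. The four functions agree on a regular tetrahedron. They vanish on a quarter of a regular octahedron, whose Voronoi parts have volumes proportional to their solid angles.

Thus $Z(\Omega,x)$ is given by one of finitely many Lipschitz functions of the vertices, each equal to $\operatorname{vol}\Omega/|\Omega|$ on the regular cell. By infinitesimal rigidity, $\Omega$ is within $CX(\Omega)$ of that cell. ∎

### A.3 Proof of Proposition 3.2

In (3.1), the four cells at an edge give its strain total weight $1/2$. On the laminate, all gaps vanish and all sites are equivalent. Summing (3.1) over a period therefore gives $v^*=4\sqrt2(1+\Phi^*)$, with $\Phi^*=O(\varepsilon^2)$.

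In the rest of this proof, $C$ is independent of $M$. For small $\varepsilon$, Proposition 3.1 and the definition of $U$ give
$$
\mathcal V-|V|v^*\ge\sum_{x\in U}\bigl(Y(x)-v^*\bigr)+(M-C)\varepsilon N .
$$
Expand $\sum_UY/(4\sqrt2)$ by (3.1). Edges meeting $U^\circ$ have weight $1/2$. At most $CN$ other edges occur, and they have weights in $[0,1/2]$ and strains at least $-\varepsilon$. The terms $q$ at sites of $U\setminus U^\circ$ total $O_M(\varepsilon^2N)$.

On edges meeting $U^\circ$, write $\tau_e=\gamma_e+\bar\tau_e$ and distribute $\bar\tau_e/2$ between the endpoints as in the definition of $\Phi$. Each piece is at most $C\varepsilon$ in absolute value. Hence
$$
\sum_{x\in U}\frac{Y(x)-v^*}{4\sqrt2}\ge\frac\Gamma2+\sum_{x\in U^\circ}\bigl(\Phi(x)-\Phi^*\bigr)-C\varepsilon N-O_M(\varepsilon^2N).
$$
Choose $M$ large and then $\varepsilon$ small. ∎

### A.4 Proof of Proposition 4.1

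Write $A\simeq B$ if $A-B$ is the sum over $U^\circ$ of a local function of order three, plus $O(\varepsilon\Gamma+\varepsilon^2N)$.

**Reduction to quadratic forms.** For an edge $xy$ of a Barlow cluster, let $u$ be its direction and $w=d_y-d_x$ the relative displacement. The linear parts of $\tau_e$ and $\gamma_e$ are $u\cdot w/2$ and $(u\cdot w-S(u))/2$.

The quadratic part of a local function of order two is unchanged by infinitesimal rigid motions. It is therefore a form in the linear strains and the matrices. Conversely, any such form can be evaluated on a packing by inserting the true strains and the matrices in a nearby frame. Different ways of doing this differ by a function of order three. Averaging over labelings removes any dependence on choices.

Regrouping such terms among nearby sites, edges and cells changes only $O(N)$ boundary terms, each of size $O(\varepsilon^2)$. A form that vanishes on compatible data is a sum of linear gaps multiplied by linear forms, so its sum is $\simeq0$. We may therefore compute with quadratic forms under the constraint (1.2), provided that each term we regroup is unchanged by infinitesimal rigid motions. The same reduction applies to the laminate, which has no gaps and no boundary.

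On a tetrahedron $T$, write $w=2(E+W)u$ with $E$ symmetric and $W$ skew. Compatibility says that $E(u)=S(u)/2$ on each edge, so the vector
$$
\xi=(E-S/2)u
$$
is orthogonal to $u$. Let $m$ be the unit vector from the center of $T$ toward the midpoint of the edge. Put $\psi(E)=\frac12(\operatorname{tr}E)^2-|E|^2$. For a quantity $\varphi$ attached to triangles, write $[\varphi]=\sum_\triangledown\varphi-\sum_\triangle\varphi$.

**Cell volumes.** We use the forms $\Xi$ and $\Theta$ of Lemma A.2 below. The dihedral angles around an edge sum to $2\pi$, so $\sum_O\Theta\simeq-\sum_T\Theta$. Counting edges and faces gives $\sum_O\Xi-\sum_T\Xi\simeq\frac23[(\sum\tau_e)^2]$. The lemma therefore yields
$$
\sum_\Omega q(\Omega)\simeq\frac12\sum_T\psi(E)+\mathcal A_1,\qquad \mathcal A_1=\frac29\Bigl[\bigl(\textstyle\sum\tau_e\bigr)^2\Bigr].
$$

**Contact distances.** The contact distance in direction $\hat u$ is the minimum, over $\zeta\perp\hat u$, of the sum of the two support functions at $\hat u+\zeta$. To second order, this sum is
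$$
2+S(\hat u)+|\zeta|^2+2\zeta\cdot S\hat u-\tfrac14\bigl(S(\hat u)^2+D(\hat u)^2\bigr).
$$
Minimizing and converting the distance to a strain gives, up to terms of order three,
$$
\bar\tau_e=\tfrac12S(\hat u)-\tfrac12|(Su)^\perp|^2-\tfrac18D(u)^2. \tag{A.4}
$$
Here $\perp$ denotes the component orthogonal to $u$.

**Contact directions.** To first order, $\hat u=u+w^\perp/2$. By (1.3), the quadratic part of $\sum_{e\ni x}Q_x(\hat u_e)$ is
$$
\sum_{e\ni x}(Q_xu)^\perp\cdot w=\sum_{T\ni x}\ \sum_{x\in e\subset T}(Q_xu)^\perp\cdot(E+W)u,
$$
with edges directed away from $x$. To eliminate $W$, define for each edge of $T$
$$
\mu(Q)=\frac{\bigl(6Q(u)-3Q(m)\bigr)m+2Qm}{4\sqrt2}.
$$

For traceless $Q$, the three edges at a corner satisfy $\sum u\times Qu=\sum u\times\mu(Q)$. To check this, take $u=(e_i+e_j)/\sqrt2$ and $m=-e_k$. The third component of each side is $\frac12(Q_{22}-Q_{11}+Q_{23}-Q_{13})$, and the others follow cyclically. Hence $\sum Qu\cdot Wu=\sum\mu(Q)\cdot Wu$ at each corner.

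Substitute $Wu=\frac12(w-Su)-\xi$ and combine the two ends of each edge. Since $(Su)^\perp\cdot Eu=Su\cdot\xi+\frac12|(Su)^\perp|^2$, the terms $|(Su)^\perp|^2$ cancel against (A.4). We obtain
$$
\sum_x\bigl(\Phi(x)+|Q_x|^2\bigr)\simeq\frac12\sum_Tf_T^0+\mathcal A_1+\mathcal A_2, \tag{A.5}
$$
where
$$
f^0_T=\frac14\sum_s|Q_s|^2+\psi(E)+\frac12\sum_{e\subset T}\bigl(Su-\mu(D)\bigr)\cdot\xi-\frac1{16}\sum_{e\subset T}D(u)^2,
$$
$$
\mathcal A_2=\frac18\sum_T\sum_{e\subset T}\mu(D)\cdot(w-Su).
$$

**The form on a tetrahedron.** For linear functions $\varphi,\varphi'$ of a matrix and an edge directed from $x$ to $y$, write
$$
\varphi\wedge\varphi'=\varphi(Q_x)\varphi'(Q_y)-\varphi(Q_y)\varphi'(Q_x).
$$
Define three corrections:
$$
\nu_0=\sum_sQ_s^2:\Bigl(\sum_{s\in e\subset T}uu^\top-I\Bigr),\qquad 
\nu_1=\frac1{\sqrt2}\sum_{e\subset T}Q(u,m)\wedge\bigl(Q(u)+\tfrac12Q(m)\bigr),
$$
$$
\nu_2=\frac1{\sqrt2}\sum_{e\subset T}\bigl(Q_xu\cdot Q_ym-Q_yu\cdot Q_xm\bigr).
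$$
We claim that
$$
f_T=f^0_T+\tfrac14\nu_0+\tfrac7{24}\nu_1-\tfrac14\nu_2. \tag{A.6}
$$

Let $E'=E-\bar Q$ and $B_k=e_ie_j^\top+e_je_i^\top$. On the two edges orthogonal to $e_k$ we have $S=2\bar Q\pm P_k$. Compatibility gives
$$
E'_{ij}=-b_k/4,\qquad E'_{kk}=a_0/2-a_k .
$$
Also $\nu_0=\sum_k\bigl(2\bar Q:P_kB_k+\operatorname{tr}(P_iP_jB_k)\bigr)$. Expanding cancels all terms involving $\bar Q$ and gives
$$
\frac14\sum_s|Q_s|^2+\psi(E)+\frac12\sum_eSu\cdot\xi+\frac{\nu_0}4
=\psi(E')+\sum_k\Bigl(\frac14|P_ke_k|^2+\frac12E':P_kB_k+\frac14\operatorname{tr}(P_iP_jB_k)\Bigr).
$$

For the other terms, consider the edge from $s=(-1,-1,1)$ to $s=(1,1,1)$. It has $u=(1,1,0)/\sqrt2$, $m=e_3$ and $D=-P_1-P_2$. With $u'=(1,-1,0)/\sqrt2$,
$$
\begin{aligned}
D(m)&=\tfrac12(b_1+b_2)+g_1-g_2, & D_{12}&=-(\sigma_1+\sigma_2+d_1-d_2),\\
D(u)&=D_{12}-\tfrac12D(m), & \sqrt2\,\mu(D)\cdot m&=\tfrac32D_{12}-D(m),\\
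\mu(D)\cdot u'&=-\tfrac14(2d_3+a_2-a_1), & \xi\cdot u'&=\tfrac12(a_2-a_1-g_3),
\end{aligned}
$$
and
$$
\sqrt2\,\xi\cdot m=-\tfrac14(b_1+b_2)-\tfrac12(\sigma_1+\sigma_2-d_1+d_2).
$$
Wedge products are evaluated by $\varphi\wedge\varphi'=\frac12(\varphi(D)\varphi'(S)-\varphi(S)\varphi'(D))$, and their terms in $\bar Q$ cancel over the six edges.

The half-turn about $e_k$ fixes $a$ and the $k$th coordinates of $b,g,\sigma,d$. It reverses their other coordinates. To sum over the six edges, we thus retain the monomials invariant under these half-turns, double them, and sum cyclically. The resulting coefficients are as follows.
$$
\begin{array}{l|cccccccc}
 & |g|^2 & g\cdot d & |d|^2 & |b|^2 & b\cdot\sigma & |\sigma|^2 & |a|^2 & a_0^2\\ \hline
\psi(E') & 0&0&0&-\frac18&0&0&-1&\frac38\\[2pt]
\frac14\sum|P_ke_k|^2 & 0&0&\frac12&\frac14&0&\frac12&0&0\\[2pt]
\frac12\sum E':P_kB_k & 0&0&0&\frac18&-\frac14&0&\frac12&0\\[2pt]
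\frac14\sum\operatorname{tr}(P_iP_jB_k) & 0&\frac12&-\frac14&0&\frac14&\frac14&-\frac18&\frac18\\[2pt]
-\frac12\sum\mu(D)\cdot\xi & 0&\frac14&\frac34&-\frac18&-\frac58&-\frac34&\frac38&-\frac18\\[2pt]
-\frac1{16}\sum D(u)^2 & -\frac1{16}&-\frac14&-\frac14&-\frac1{64}&-\frac18&-\frac14&0&0\\[2pt]
\frac7{24}\nu_1 & 0&0&-\frac7{24}&0&0&\frac7{24}&\frac7{48}&-\frac7{48}\\[2pt]
-\frac14\nu_2 & 0&-\frac12&-\frac14&0&\frac34&\frac14&\frac18&-\frac18\\[2pt] \hline
\text{total} & -\frac1{16}&0&\frac5{24}&\frac7{64}&0&\frac7{24}&\frac1{48}&\frac5{48}
\end{array}
$$
This proves (A.6).

By (1.3), $\sum_T\nu_0\simeq0$. In view of (A.5), it remains to show that
$$
\mathcal A_1+\mathcal A_2-\frac7{48}\sum_T\nu_1+\frac18\sum_T\nu_2\simeq\sum_\triangle J_\triangle. \tag{A.7}
$$

**Twin layers.** At an edge outside the twin layers, the two tetrahedra have opposite vectors $m$. The summands of $\mathcal A_2$, $\nu_1$ and $\nu_2$ are odd in $m$, so they cancel there. From now on, sums over $e$ refer to edges in twin layers.

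Direct each such edge counterclockwise around its triangle $\triangle$, let $t=n\times u$, and use the components (4.2). The two tetrahedra have $m=-\sqrt{2/3}\,t\pm n/\sqrt3$. Adding their contributions gives
$$
\sum_T\nu_1\simeq\frac2{\sqrt3}\sum_e\Bigl(\bigl(\tfrac23p_1-\tfrac12z\bigr)\wedge p_2-\tfrac13v_1\wedge v_2\Bigr),\qquad
\sum_T\nu_2\simeq-\frac2{\sqrt3}\sum_e\bigl(2p_1\wedge p_2+v_1\wedge v_2\bigr). \tag{A.8}
$$
In the same way, with $k_1=\frac32p_1-z$,
$$
\mathcal A_2\simeq-\frac1{4\sqrt3}\sum_ek_1(D)\bigl(t\cdot w-p_2(S)\bigr). \tag{A.9}
$$

We evaluate brackets by the following rule. Suppose that an isometry-invariant quadratic form $\varphi$ on triangles couples each ordered pair of distinct vertices $x,y$ through
$$
(k+\beta p_2)(Q_x)\cdot(k'-\beta'p_2)(Q_y).
$$
Here $u$ points from $x$ to $y$, $t$ points into the triangle, and $k,k'$ are linear combinations of $z$ and $p_1$. Terms involving a single vertex cancel in $[\varphi]$ between opposite triangles at that vertex. The two triangles at an edge have opposite $t$, and hence opposite $p_2$. Therefore
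$$
[\varphi]\simeq2\sum_e(\beta'k+\beta k')\wedge p_2. \tag{A.10}
$$

At a corner $x$ of a triangle, let $\Pi_x$ be $p_1(Q_x)$ computed with the angle bisector in place of $u$. In the basis of an edge $xy$, it equals $\frac12p_1+\frac{\sqrt3}2p_2$ at $x$ and $\frac12p_1-\frac{\sqrt3}2p_2$ at $y$. Compatibility gives $2\sum\tau_e=\sum_x(\Pi_x-z_x)$ on each triangle. Applying (A.10) with $k=k'=\frac12p_1-z$ and $\beta=\beta'=\sqrt3/2$ yields
$$
\mathcal A_1\simeq\sqrt3\sum_e\Bigl(\frac{p_1}{18}-\frac z9\Bigr)\wedge p_2. \tag{A.11}
$$

For $\mathcal A_2$, note that $t\cdot w/2$ is the angle through which the edge turns within the layer. Each of the three lines through a site carries one incoming and one outgoing edge. The outgoing value of $t\cdot w$ minus the incoming value equals the total change of the three face angles on the right of the line minus that on the left. A triangle $\triangle$ at the site lies to the left of the two lines bounding it and to the right of the third. The reverse holds for $\triangledown$. Thus
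$$
\sum_ek_1(D)\,t\cdot w\simeq\Bigl[\sum_x(3\Pi_x-z_x)\dot\phi_x\Bigr],
$$
where $\dot\phi_x$ is the change of the angle at $x$.

By the cosine rule, $\sqrt3\,\dot\phi_x$ is twice the strain of the opposite edge minus the strains of the two adjacent edges. Under compatibility, $Q_y$ contributes $(k_2-\sqrt3p_2)/(2\sqrt3)$ to $\dot\phi_x$, where $k_2=-\frac12z-2p_1$. Rule (A.10) therefore turns the last display into $\sum_e(k_1+\frac32k_2)\wedge p_2$.

Moreover, $\sum_ek_1(D)p_2(S)\simeq\sum_ek_1\wedge p_2$, because the single-vertex terms telescope along lines. Substitution in (A.9) gives
$$
\mathcal A_2\simeq\sqrt3\sum_e\Bigl(\frac{p_1}4+\frac z{16}\Bigr)\wedge p_2. \tag{A.12}
$$

Insert (A.8), (A.11) and (A.12) into the left side of (A.7). The coefficient of $z\wedge p_2$ is $\sqrt3\,(-\frac19+\frac1{16}+\frac7{144})=0$. What remains is
$$
\sqrt3\sum_e\Bigl(\frac2{27}\,p_1\wedge p_2-\frac{11}{216}\,v_1\wedge v_2\Bigr).
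$$
Both wedges are unchanged when $(u,t)$ is rotated. Around $\triangle$, the sum of $p_1\wedge p_2$ is $\frac{3\sqrt3}2(|p^+|^2-|p^-|^2)$, and likewise for $v$. This gives (4.3) and proves (A.7). ∎

**Lemma A.2.** *For a cell $\Omega$, let $\dot\theta_e$ be the first-order change of its dihedral angle at $e$, and set*
$$
\Xi(\Omega)=-\frac74\sum_e\tau_e^2+\frac13\sum_{\rm faces}\Bigl(\sum_{e\subset{\rm face}}\tau_e\Bigr)^2,\qquad 
\Theta(\Omega)=\frac3{2\sqrt2}\sum_e\tau_e\dot\theta_e .
$$
*Up to terms of order three,*
$$
6q(T)=\psi(E)=\Xi(T)-\tfrac1{12}\Theta(T),\qquad 6q(O)=2\,\Xi(O)+\tfrac16\Theta(O).
$$

*Proof.* A linear map with Gram matrix $I+2E$ produces strains $E(u)$. It multiplies volume by $1+\operatorname{tr}E+\psi(E)+O(|E|^3)$. Thus $6q(T)=\psi(E)$, and $6q(O)=4\psi(E)$ for an affinely deformed octahedron.

The same map changes a dihedral angle $\theta$ by $\sin\theta\,(E(u\times m)-E(m))$, where $m$ is the outward bisector. For both cells, $\sin\theta=2\sqrt2/3$. Let $A=\sum_k(E_{kk}-\frac13\operatorname{tr}E)^2$ and $B=\sum_{i<j}E_{ij}^2$. On $T$,
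$$
\sum_e\tau_e^2=\tfrac23(\operatorname{tr}E)^2+\tfrac12A+2B,\qquad 
\sum_{\rm faces}\Bigl(\sum\tau_e\Bigr)^2=4(\operatorname{tr}E)^2+4B,\qquad 
\Theta=\tfrac32A-2B.
$$
On $O$, these three quantities are multiplied by $2$, $2$ and $-2$. Since $\psi(E)=\frac16(\operatorname{tr}E)^2-A-2B$, both identities hold for affine deformations.

The remaining deformations of $O$ move both vertices $\pm\sqrt2e_k$ by a common vector $t_k$. Modulo translations, they form two irreducible representations of the octahedral group, which are inequivalent to each other and to the affine ones. It therefore suffices to test $(t_1,t_2,t_3)=(0,0,e_3)$ and $(e_3,-e_3,0)$.

Both deformations preserve the three diagonal vectors, and hence the volume. Their exact strains sum to $\frac12\sum_{i<j}|t_i-t_j|^2$, so the quadratic form $6q(O)$ takes the values $-1$ and $-3$. In both cases, the eight edges meeting $\pm\sqrt2e_3$ have linear strain $\pm1/\sqrt8$, and the others have none. On these eight edges, $\dot\theta_e/\sin\theta$ equals $-\tau_e$ in the first case and $3\tau_e$ in the second. The three quantities displayed above are thus $(1,4,-1)$ and $(1,0,3)$. Hence $2\,\Xi+\Theta/6$ equals $-1$ and $-3$, as required. ∎

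### A.5 Proof of Proposition 4.2

**A single tetrahedron.** For $\theta\in\mathbb R^3$ we have $\theta\cdot g=\frac14\sum_sQ_s:M_s$, where
$$
M_s=\operatorname{diag}(s_3\theta_3-s_2\theta_2,\ s_1\theta_1-s_3\theta_3,\ s_2\theta_2-s_1\theta_1).
$$
Let $\phi(s)$ be the largest diagonal entry of $M_s$. Since $M_s$ is traceless and $M_{-s}=-M_s$, the trace inequality for symmetric matrices gives
$$
Q_s:M_s\le(\lambda_1-\lambda_2)\phi(s)+(\lambda_2-\lambda_3)\phi(-s).
$$

We bound the sum of $\phi$ over each of the two classes $s_1s_2s_3=\pm1$. Permutations and sign changes of $\theta$ preserve or exchange these sums, so we may assume that $\theta_1\ge\theta_2\ge\theta_3\ge0$. The sums are then
$$
3\theta_1+\theta_2+\max\{\theta_1-\theta_2,\ \theta_2+\theta_3\}
$$
and
$$
2\theta_1+\theta_2+\theta_3+\max\{\theta_1-\theta_2,\ \theta_2-\theta_3\}+\max\{\theta_2+\theta_3,\ \theta_1-\theta_3\}.
$$
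Each is at most $\max\{4\theta_1,\ 3\theta_1+2\theta_2+\theta_3\}$. Consequently, for every $\theta$,
$$
\theta\cdot g\le\varepsilon\max\Bigl\{\max_k|\theta_k|,\ \tfrac{\sqrt{14}}4|\theta|\Bigr\}.
$$
Taking $\theta=g$ gives $|g|^2\le\max\{\varepsilon(\varepsilon-\kappa_T),\ 7\varepsilon^2/8\}\le\varepsilon^2-\varepsilon\kappa_T/8$. By (4.1),
$$
f_T\ge-\frac{\varepsilon^2}{16}+\frac{\varepsilon\kappa_T}{128}.
$$

**A quadratic bound on a bipyramid.** By homogeneity, we may take $\varepsilon=1$. The possible spectra and matrices then form a compact set, so it suffices to prove $F_T>-1/16$.

At vertex $j$ of the common face, let $\zeta_j$ be the outward radial unit vector and $\chi_j=n\times\zeta_j$. Put
$$
G_j=Q_j(\chi_j,n),\quad H_j=Q_j(\zeta_j,\chi_j),\quad R_j=Q_j(\zeta_j,n),\quad \Pi_j=\tfrac12\bigl(Q_j(\zeta_j)-Q_j(\chi_j)\bigr).
$$
For a real triple $X$, let $\bar X$ be its mean and $\hat X=\frac13\sum_jX_j\omega^{-j}$. Its mean square is $\bar X^2+2|\hat X|^2$. In the basis $(\zeta_3,\chi_3,n)$,
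$$
p^-=\bar\Pi+\mathrm i\bar H,\qquad v^+=\bar R+\mathrm i\bar G,\qquad |p^+|=|\hat\Pi-\mathrm i\hat H|,\qquad v^-=\hat R+\mathrm i\hat G .
$$
We first show that, for any five traceless matrices,
$$
F_T\ge-\tfrac14\bar G^2-\tfrac3{16}\bar H^2-\tfrac18|v^-|^2+\tfrac14\bar\Pi^2+\tfrac3{16}|p^+|^2. \tag{A.13}
$$

Take the apex of $T$ at $s=(1,1,1)$. The base matrices are then $P_1,P_2,P_3$ plus a common matrix, and
$$
n=(1,1,1)/\sqrt3,\qquad\zeta_3=(-1,-1,2)/\sqrt6,\qquad\chi_3=(1,-1,0)/\sqrt2 .
$$
In this basis, a traceless matrix $P$ has components
$$
\begin{aligned}
\Pi&=\tfrac12P_{33}+\tfrac13(2P_{12}-P_{13}-P_{23}), & R&=\tfrac{\sqrt2}6(3P_{33}-2P_{12}+P_{13}+P_{23}),\\
H&=\tfrac1{2\sqrt3}(P_{22}-P_{11}+2P_{13}-2P_{23}), & G&=\tfrac1{\sqrt6}(P_{11}-P_{22}+P_{13}-P_{23}).
\end{aligned} \tag{A.14}
$$
Passing from $T$ to its mirror image $T'$ reverses $R$ and $G$ and preserves the other base components.

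Both sides of (A.13) are invariant under the six symmetries of the bipyramid that fix its apexes. We may therefore check the three isotypic components of this action separately.

*The trivial representation.* Here $g=d=0$, and each of $a,b,\sigma$ has three equal entries, which we denote by the same letter. Then
$$
f_T=\tfrac{21}{64}b^2+\tfrac78\sigma^2+a^2\ge\tfrac{21}{64}b^2+\tfrac7{15}(a-\sigma)^2 .
$$
By (A.14), $b=\frac23\bar\Pi+\frac{2\sqrt2}3\bar R$ and $a-\sigma=\bar\Pi-\bar R/\sqrt2$. Averaging over $T,T'$ and adding $J_\triangle$ gives
$$
F_T\ge\tfrac{67}{240}\bar\Pi^2+\tfrac{71}{240}\bar R^2 .
$$

*The sign representation.* Only $g$ and $d$ are nonzero, and each has three equal entries. Then $f_T=-\frac3{16}g^2+\frac58d^2$, with $g=-\bar H/\sqrt3+\sqrt{2/3}\,\bar G$ and $d=-\bar H/\sqrt3-\bar G/\sqrt6$. The same averaging gives
$$
F_T=-\tfrac3{16}\bar H^2-\tfrac14\bar G^2 .
$$

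*The two-dimensional representation.* It suffices to consider vectors fixed by the exchange of the first two coordinates. Then $a,b,\sigma$ are multiples of $(-1,-1,2)$, and $g,d$ are multiples of $(1,-1,0)$. Denoting the multipliers by the same letters, we have
$$
f_T=-\tfrac18g^2+\tfrac{21}{32}b^2+\tfrac74\sigma^2+\tfrac5{12}d^2+\tfrac18a^2 .
$$
Put $\beta_1=g+\frac32b$, $\beta_2=\sigma+\frac12a$ and $\beta_3=d-\frac32a$. Completing the squares in $b$ and $a$ gives
$$
f_T\ge-\tfrac7{32}\beta_1^2+\tfrac1{96}\bigl(119\beta_2^2+70\beta_2\beta_3+15\beta_3^2\bigr).
$$

The matrix $P=P_3-\frac12(P_1+P_2)$ depends only on the base. It has $P_{33}=\beta_1$, $P_{12}=\beta_2-\beta_3$ and $P_{13}=P_{23}=-2\beta_2-\beta_3$. Set
$$
X_1=\tfrac12\beta_1+2\beta_2,\qquad X_2=\tfrac12\beta_1-\beta_2,\qquad X_3=\beta_2+\beta_3 .
$$
By (A.14), $p^+=\frac23X_1$ and $v^-=\frac{2\sqrt2}3X_2$, while $P(n)=-2X_3$. Thus the mirror reverses only $X_2$, and
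$$
\tfrac12(f_T+f_{T'})\ge-\tfrac5{216}X_1^2+\tfrac5{36}X_1X_3+\tfrac5{32}X_3^2-\tfrac{17}{54}X_2^2\ge-\tfrac{35}{648}X_1^2-\tfrac{17}{54}X_2^2 .
$$
Adding $J_\triangle$ gives $F_T\ge\frac{61}{288}|p^+|^2-\frac18|v^-|^2$. This completes the proof of (A.13).

**The spectral constraint.** The Cauchy–Schwarz inequality gives
$$
\tfrac12|v^-|^2\le2|\hat G|^2+\tfrac23|\hat R|^2,\qquad \tfrac12|\hat\Pi|^2\le\tfrac34|p^+|^2+\tfrac32|\hat H|^2. \tag{A.15}
$$
Combining these bounds with (A.13), we find
$$
-4F_T\le\frac13\sum_j\Bigl(G_j^2+\frac34H_j^2+\frac13R_j^2-\frac14\Pi_j^2\Bigr). \tag{A.16}
$$

Fix $j$. Let $x_1,x_2,x_3$ be the diagonal entries of $Q_j-\frac12(\lambda_1+\lambda_3)I$ in the basis $(\chi_j,n,\zeta_j)$, so that $\Pi_j=(x_3-x_1)/2$. This matrix has extreme eigenvalues $\pm\frac12$. Its rows therefore have length at most $\frac12$, and the second elementary symmetric function of its eigenvalues is $-\frac14$. Dropping the index $j$, we obtain
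$$
G^2+H^2+x_1^2\le\tfrac14,\qquad G^2+R^2+x_2^2\le\tfrac14,\qquad G^2+H^2+R^2-(x_1x_2+x_1x_3+x_2x_3)=\tfrac14 .
$$
Adding these relations with weights $\frac23,\frac14,\frac1{12}$ gives
$$
G^2+\frac34H^2+\frac13R^2-\frac14\Pi^2\le\frac14-\frac1{48}\,x^\top\begin{pmatrix}35&-2&-5\\-2&12&-2\\-5&-2&3\end{pmatrix}x .
$$
The leading principal minors are $35$, $416$ and $768$, so the matrix is positive definite. By (A.16), $F_T\ge-1/16$.

Suppose that equality holds. Then $x=0$ at each base vertex, and all three relations above are equalities. Taking traces gives $\lambda_1+\lambda_3=0$, and the relations give $H_j=R_j=0$ and $|G_j|=\frac12$. Equality in the first bound of (A.15) forces $\hat G=0$. The base is therefore the propeller of Example 4, up to sign.

These base data lie in the sign representation, whereas data supported on the apexes lie in the other two. Hence $F_T$ equals $-1/16$ plus the value of $F_T$ on the apex data alone. If the only nonzero matrix on $T$ is an apex matrix $Q$, then every $P_k$ equals $Q/2$, and (4.1) gives
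$$
f_T\ge\frac1{64}\sum_kQ_{kk}^2+\frac1{192}\sum_{i<j}Q_{ij}^2>0 .
$$
Since $0\notin\mathcal O$, equality is impossible. ∎

### A.6 Proof of Proposition 5.1

**Laminar sites.** For $Q\in\mathcal O$, let $\kappa(Q)=(\lambda_1-Q_{11})+(Q_{22}-\lambda_3)$. Both summands are nonnegative, and $|Q|=|\Lambda|$. Hence
$$
|\operatorname{diag}(Q-\Lambda)|\le2\kappa(Q),\qquad |Q-\Lambda|^2=-2\Lambda:(Q-\Lambda)\le C\varepsilon\kappa(Q). \tag{A.17}
$$
The same holds for any permutation of $\Lambda$, with the corresponding definition of $\kappa$.

Call $T$ *aligned* if $\kappa_T\le c_2\varepsilon$, where $c_2$ is a small constant. An aligned tetrahedron belongs to no bipyramid. Relabel it so that $g_3=\max_k|g_k|$. Then $\kappa_T$ is the mean of the four values $\kappa(Q_s)$, taken relative to $\Lambda$ when $s_3=1$ and to $\Lambda'$ when $s_3=-1$. By (A.17), the four matrices are within $C\sqrt{c_2}\,\varepsilon$ of a laminate pattern.

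Such a pattern is determined by its values on any one edge. If the two values differ, their difference determines the axis normal to the square layers. If they agree, this axis is the coordinate axis orthogonal to the edge. One matrix and the axis determine the other matrix. For small $c_2$ and $\varepsilon$, two aligned tetrahedra sharing an edge therefore follow the same pattern.

Call a site *laminar* if all sites within distance $40$ belong to $U^\circ$ and all their tetrahedra are aligned. The neighborhood of a laminar site is face-centered cubic and follows a single pattern. We may thus identify it with a piece of the laminate, uniquely up to symmetries of the laminate. The number of nonlaminar sites is at most $C\mathcal E/\varepsilon$.

Near a laminar site, let $\Delta\tau_e$ be the difference between $\tau_e$ and its laminate value. Define $\Delta Q_y$ in the same way, with $Q_y$ expressed in the frame of $y$, and let $\kappa_y$ be the corresponding value of $\kappa$. All three quantities are $O(\varepsilon)$. Unmarked sums below run over laminar sites or over edges meeting them. Changing the range by a bounded distance affects at most $C\mathcal E/\varepsilon$ terms.

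**A summed Taylor formula.** By infinitesimal rigidity, a local function $H$ can be written as a smooth function of nearby strains and of the matrices in their site frames. We treat these as independent variables. By averaging, we may take this expression to be invariant under the cubic symmetries fixing $x$. Let $H_1$ and $H_2$ bound its first and second derivatives within $O(\varepsilon)$ of the base point.

Expand $H(x)$ about the laminate and sum over laminar $x$. Away from nonlaminar sites, the total coefficient of $\Delta\tau_e$ depends only on the orbit of $e$. The total coefficient of $\Delta Q_y$ is a matrix invariant under the three coordinate reflections, so it is diagonal. Let $\mathcal S_1$ and $\mathcal S_2$ be the sums of $\Delta\tau_e$ over the two edge orbits. By (A.17),
$$
\Bigl|\sum\bigl(H(x)-H^*\bigr)\Bigr|\le CH_1\Bigl(|\mathcal S_1|+|\mathcal S_2|+\sum\kappa_y+\mathcal E\Bigr)+CH_2\Bigl(\sum(\Delta\tau_e)^2+\sum|\Delta Q_y|^2+\varepsilon\mathcal E\Bigr). \tag{A.18}
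$$
The terms in $\mathcal E$ account for the boundary. Only derivatives with respect to strains enter the coefficients of $\mathcal S_1$ and $\mathcal S_2$.

**The quadratic terms.** The frames of a site $y$ and of a tetrahedron $T\ni y$ agree on the laminate. They therefore differ by at most $C\sum_{e\text{ near }y}|\Delta\tau_e|$. Each summand of $\kappa$ is a positive semidefinite quadratic form of norm $\varepsilon$, evaluated on a frame vector. It follows that
$$
\kappa_y\le C\kappa_T+C\varepsilon\sum_{e\text{ near }y}(\Delta\tau_e)^2 .
$$

The function $\bar\tau_e$ vanishes identically when the two matrices vanish, so its derivatives with respect to strains are $O(\varepsilon)$. The laminate has no gaps. Thus, for $e=xy$,
$$
|\Delta\tau_e|\le\gamma_e+C\bigl(|\Delta Q_x|+|\Delta Q_y|\bigr)+C\varepsilon\sum_{e'\text{ near }e}|\Delta\tau_{e'}| .
$$
Square this inequality and sum it, using $\gamma_e\le C\varepsilon$, (A.17) and the bound on $\kappa_y$. This gives $\sum(\Delta\tau_e)^2\le C\varepsilon\mathcal E+C\varepsilon^2\sum(\Delta\tau_e)^2$. For small $\varepsilon$ we conclude that
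$$
\sum(\Delta\tau_e)^2\le C\varepsilon\mathcal E,\qquad\sum\kappa_y\le C\mathcal E,\qquad\sum|\Delta Q_y|^2\le C\varepsilon\mathcal E. \tag{A.19}
$$

**The linear terms.** For each edge orbit, let $H(x)$ be half the sum of $\bar\tau_e$ over the edges of that orbit at $x$. This function has the symmetries of the laminate, which are all that the proof of (A.18) uses. Its strain derivatives are $O(\varepsilon)$, and its other derivatives are bounded. Since $\tau_e=\gamma_e+\bar\tau_e$, (A.18) and (A.19) give
$$
|\mathcal S_1|+|\mathcal S_2|\le C\mathcal E+C\varepsilon\bigl(|\mathcal S_1|+|\mathcal S_2|\bigr).
$$
Hence $|\mathcal S_1|+|\mathcal S_2|\le C\mathcal E$.

For a local function $\mathcal R$ of order three, we have $H_1=O(\varepsilon^2)$ and $H_2=O(\varepsilon)$. By (A.18), the laminar sites contribute $O(\varepsilon^2\mathcal E)$ to $\sum_{U^\circ}(\mathcal R-\mathcal R^*)$. There are at most $C\mathcal E/\varepsilon$ other sites, and each contributes $O(\varepsilon^3)$. This proves the inequality.

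If $\mathcal E=0$, then every site is laminar, and (A.19) shows that every $\Delta\tau_e$ and every $\Delta Q_y$ vanishes. Each cell, together with its matrices, is then congruent to the corresponding cell of the laminate. These congruences agree across faces, so the whole packing is congruent to the laminate. ∎
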